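\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\hX}{\widehat X}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ii}{\mathrm i}
\newcommand{\zR}{\zeta_{\mathrm R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ai}{Ai}
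\DeclareMathOperator{\erfc}{erfc}

\begin{document}

\title{An asymptotic MacMahon formula for\\ doubly periodic lozenge tilings of a hexagon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a factor $1+o(1)$, the partition function of lozenge tilings of a large hexagon with doubly periodic weights. The period, the positive weights and the rational proportions of the hexagon are arbitrary. In particular the spectral curve may have any genus, gas phases may be present, and no genericity assumption is made. The answer is the product of $e^{N^2F}$, a ratio of theta functions on the spectral curve and on a double cover of it, and one further factor. That factor is an explicit multiple of $N^{-1/12}$ when the cover is ramified. Otherwise it is $1$, except at one type of critical point, where it is the value at $0$ of the GUE Tracy--Widom distribution function.

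The proof writes the partition function exactly in terms of the determinant of a Laplacian on a rank two bundle over the spectral curve, and carries out a steepest descent analysis on the metric of that bundle. No differential identity in the weights has to be integrated, which is why the constant term is accessible in every genus.
\end{abstract}

\section{Introduction}

Take a hexagon in the triangular lattice, and give a positive weight to each position that a lozenge can occupy. The weight $\mathrm W(\mathsf T)$ of a tiling $\mathsf T$ is the product of the weights of its lozenges. A random tiling has law $\mathrm W(\mathsf T)/Z$, where $Z=\sum_{\mathsf T}\mathrm W(\mathsf T)$ is the partition function. When all weights are $1$, MacMahon's product formula \cite{Mac} evaluates $Z$. For the regular hexagon of side $N$ it gives
\begin{equation}\label{macmahon}
Z\sim e^{\zR'(-1)}\Big(\frac{8}{3N}\Big)^{1/12}\Big(\frac{27}{16}\Big)^{3N^2/2},
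\end{equation}
where $\zR$ is the Riemann zeta function.

For doubly periodic weights, $Z$ is a block Toeplitz determinant whose symbol varies with $N$. This symbol is the weight of the non-Hermitian matrix valued orthogonal polynomials of Duits and Kuijlaars \cite{DK}. The geometry is governed by a spectral curve, whose genus counts the gas phases \cite{KOS}. Two models of genus $0$ were analyzed in \cite{CDKL,Ch} by means of scalar orthogonal polynomials, and Charlier \cite{Ch} singled out positive genus as the case that needs new techniques. A symmetric $3\times3$ periodic family of genus $1$ has since been treated by Kuijlaars \cite{Kui} and by van Horssen and Kuijlaars \cite{vHK}. These papers study the polynomials and the correlation kernel. For the partition function with general periodic weights, we are aware only of the leading term of $\log Z$, which is given by the variational principle \cite{CKP,KOS}.

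Our main result, Theorem \ref{main}, is the analogue of \eqref{macmahon} for all periodic weights, with every factor explicit. There is no term of order $N$ in $\log Z$. The coefficient of $\log N$ takes only the values $-\frac1{12}$ and $0$, whatever the genus. The gas phases appear through a theta function evaluated along a linear flow. The proof has three steps.
\begin{enumerate}
\item We express $Z$ through a rank two bundle $E_N$ on the spectral curve. For a large class of metrics on $E_N$, $\log Z^2$ equals the logarithm of the determinant of a Laplacian, plus a Dirichlet integral, plus an explicit term (Proposition \ref{exact}).
\item We solve an equilibrium problem on the spectral curve. Counting zeros on the real ovals shows that only three kinds of singular points can occur.
\item We build a metric from the equilibrium solution and from local models at its singular points. In this metric $E_N$ is close to the direct image of a line bundle on a double cover, and the determinant becomes a theta function.
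\end{enumerate}

\paragraph*{Related works.} For the periodic Aztec diamond there are exact formulas in any genus \cite{BB,BdT}. The Wiener--Hopf techniques used in \cite{BB} fail for the hexagon; see the discussion in \cite{vHK}. Refined asymptotics for uniform tilings of many polygons are developed in \cite{BGG}. Asymptotics with the constant term for geometric last passage percolation, which correspond to scalar Toeplitz determinants, are in \cite{BCMS}. Theta functions in partition function asymptotics are familiar from multi-cut matrix models \cite{BDE}.

Several of our ingredients come from elsewhere. The double cover of the spectral curve appears in \cite{BoBo,vHK}, and quadratic differentials for this problem in \cite{Ch,BGK}. Our equilibrium problem is a harmonic map to a tree, in the sense of \cite{GS,CTV}, and the use of such maps in WKB analysis goes back to \cite{KNPS}. We claim no novelty for that point of view. Syzygy bundles and tilings of the hexagon are linked through the weak Lefschetz property \cite{BK,CN}. The recent preprint \cite{Tau} also realizes finite Kasteleyn matrices as maps on cohomology and uses determinants of cohomology. Quillen metrics were applied to large $N$ limits of quantum Hall states in \cite{KMMW}. Our third step is modelled on the Deift--Zhou method \cite{DZ}.

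\section{Model and background}

Throughout, $\{i,j,l\}=\{1,2,3\}$ and indices are read modulo $3$.

\subsection{Definition of the model}

In a lattice triangle of side $n$, label the upward (black) unit triangles by the monomials of degree $n-1$ in $t_1,t_2,t_3$. Label the downward (white) ones by the monomials of degree $n-2$. A lozenge of type $i$ is a pair $(t^{\mathbf n},t^{\mathbf n}t_i)$. Fix $p\ge1$, and give this lozenge a weight $\mathsf w_i(\mathbf n)>0$ that depends only on $\mathbf n$ modulo $p$. Here $n_1+n_2+n_3\equiv-2 \pmod p$. Every doubly periodic weighting has this form for some $p$. Let $A_i$ be the product of the $p^2$ weights of type $i$.

Fix positive integers $a_1,a_2,a_3$, and put
\[
m=a_1+a_2+a_3,\qquad d_i=m-a_i .
\]
From the triangle of side $pNm$, remove the monomials divisible by some $t_i^{pNd_i}$. What remains is a hexagon with sides $pNa_1$, $pNa_2$, $pNa_3$. Its partition function is denoted $Z_N$. By Kasteleyn's theorem, $Z_N$ is the absolute value of the determinant of the operator
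\[
\mathsf K\,t^{\mathbf n}=\sum_i\mathsf w_i(\mathbf n)\,t^{\mathbf n}t_i
\]
from the white to the black triangles of the hexagon.

\subsection{The spectral curve}

Put $x_i=t_i^p$. The monomials of degree $\equiv-1$ and of degree $\equiv-2$ modulo $p$ span two free $\Z[x_1,x_2,x_3]$-modules. We give grade $d$ to the degrees $pd-1$ and $pd-2$ respectively. The generators are the monomials with all exponents less than $p$, and they have grade $1$ or $2$. The two modules therefore define bundles $\cB$ and $\cW$ on $\PP^2_\Z$ which are sums of copies of $\cO(-1)$ and $\cO(-2)$. Over $\C$ we have a map $\mathsf K:\cW\to\cB$. Its determinant is a form of degree $p$, in which $x_i^p$ has coefficient $\pm A_i$. The curve $\det\mathsf K=0$ is the spectral curve.

We use the following results of Kenyon and Okounkov \cite[Theorem 1 and Section 2.2]{KO}; see also \cite{KOS}.
\begin{itemize}
\item The spectral curve is a Harnack curve. It is irreducible, and its only singularities are isolated real nodes off the axes. Its normalization $X$, of genus $g$, has real ovals $O_0,\dots,O_g$, which cut it into two planar halves. The set $\cZ$ of zeros of $x_1x_2x_3$ lies on $O_0$. The zeros of $x_1$, of $x_2$ and of $x_3$ lie in three disjoint arcs.
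\item The section of $\operatorname{coker}\mathsf K$ defined by a vertex has exactly one zero, a simple one, on each of the \emph{inner ovals} $O_1,\dots,O_g$. At each node all cofactors of $\mathsf K$ vanish.
\end{itemize}
So the cokernel has rank one, is torsion free on the curve, and is not locally free at the nodes. It is therefore the direct image of a real line bundle $L$ on $X$. This bundle has odd degree on every inner oval. Since $\cB$ and $\cW$ have no cohomology, neither has $L$, and $\deg L=g-1$.

\subsection{Theta functions and Quillen metrics}

Let $Y$ be a compact Riemann surface with period matrix $B$, and let $L'$ be a line bundle of degree $g(Y)-1$. Let $e$ be the Abel image of $L'$, shifted by the vector of Riemann constants. We write
\[
\Theta_Y(L')=e^{-\pi\im e\cdot(\im B)^{-1}\im e}\,|\theta(e\,|B)| .
\]
This vanishes exactly when $L'$ has a nonzero section. We set $\Theta_Y=1$ in genus $0$, and multiply over components if $Y$ is disconnected. Only ratios of values of $\Theta_Y$ occur below, and they do not depend on the homology basis.

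Fix a conformal metric on $X$. For a holomorphic bundle $E$ with Hermitian metric $H$, the line $\lambda(E)=\det H^0(E)\otimes\det H^1(E)^{-1}$ carries the Quillen norm \cite{Qu}. If $\chi(E)=0$, let $\cD(E,H)$ be the zeta-regularized determinant of $\bar\partial^*\bar\partial$, taken to be $0$ if there is a kernel. If $E$ has no cohomology, the canonical element $1\in\lambda(E)$ has $\|1\|^2=1/\cD(E,H)$. We need three facts from \cite{Qu,BGS}.
\begin{itemize}
\item[(Q1)] Along a path of metrics $H_t$ with curvatures $F_t$,
\[
\frac{d}{dt}\log\|s\|^2=\int_X\tr\Big(H_t^{-1}\dot H_t\Big(\frac{\ii F_t}{2\pi}+\frac12c_1(TX)\Big)\Big),\qquad s\in\lambda(E).
\]
For a line bundle, replacing $H$ by $e^{-\psi}H$ thus increases $\log\|s\|^2$ by
$-\int\psi\,(c_1(H)+\frac12c_1(TX))+\frac1{8\pi}\int|\nabla\psi|^2$.
\item[(Q2)] Let $0\to E'\to E\to E''\to0$ be exact, with the induced metrics and second fundamental form $\beta\,d\bar z$. Under $\lambda(E)\cong\lambda(E')\otimes\lambda(E'')$,
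\[
\log\|s'\otimes s''\|^2=\log\|s'\|^2+\log\|s''\|^2+\frac1\pi\int_X|\beta|^2\,d^2z ,
\]
where $d^2z$ is Lebesgue measure.
\item[(Q3)] On a fixed Hermitian bundle, $\cD$ is a smooth function of the $\bar\partial$-operator. In particular it is Lipschitz for some $C^n$ norm near any compact family. In a holomorphic family of Hermitian bundles on $X$, the first Chern form of $\lambda$ is the degree two part of $\int_X\mathrm{Td}(TX)\,\mathrm{ch}(E,H)$.
\end{itemize}

\section{Statement of results}

\subsection{The equilibrium problem}

\begin{definition}\label{triple}
An \emph{equilibrium triple} consists of continuous functions $u_1,u_2,u_3:X\setminus\cZ\to[0,\infty)$, invariant under complex conjugation, such that the sets $D_i=\{u_i>0\}$ are disjoint and the following hold.
\begin{itemize}
\item[(a)] $u_i$ is harmonic on $D_i$, and $u_i+\frac{d_i}2\log|x_i/x_j|$ extends harmonically to the zeros of $x_i$. We add these zeros to $D_i$.
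\item[(b)] Each point outside $D_1\cup D_2\cup D_3$ is the origin of a coordinate $z$ in which $u_1+u_2+u_3=|\re z^{k/2}|$, for some integer $k\ge2$. Of the $k$ sectors where this function is positive, adjacent ones lie in different $D_i$.
\end{itemize}
\end{definition}

\begin{proposition}\label{existence}
An equilibrium triple exists.
\end{proposition}

Fix any such triple. We call $i$ the \emph{label} of the points of $D_i$. A \emph{triple point} is a point in the closure of all three sets $D_i$.

The forms $(2\partial u_i)^2$ on $D_i$ combine to a meromorphic quadratic differential $Q$, with double poles on $\cZ$. Let $\varpi:\hX\to X$ be the normalized double cover on which $\sqrt Q$ is single valued. Over $D_i$ it has a $+$ sheet and a $-$ sheet, on which $\sqrt Q=\pm2\partial u_i$.

\begin{proposition}\label{regimes}
Exactly one of the following holds.
\begin{itemize}
\item[\rm I.] $Q$ has two non-real zeros $P_\pm$. They are simple, conjugate, and the only triple points. The cover $\hX$ is branched there and has genus $2g$.
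\item[\rm II.] All zeros of $Q$ are real, and $\hX$ is connected and unramified, of genus $2g-1$.
\item[\rm III.] All zeros of $Q$ are real, and $\hX$ consists of two copies of $X$.
\end{itemize}
In cases {\rm II} and {\rm III} there is at most one triple point. Up to a permutation of the labels, its sectors are labelled $(1,2,3,2)$, so that $k=4$, or $(1,2,3,1,3,2)$, so that $k=6$.
\end{proposition}

In case I, define $\fr>0$ as follows. The Green function of the half of $X$ containing $P_+$, with pole $P_+$, equals $-\log|z|+\log\fr+o(1)$, where $z$ is the coordinate of Definition \ref{triple}(b).

\subsection{Three line bundles}

For a closed curve $\Gamma$ avoiding the triple points, let $3\nu(\Gamma)$ be the number of its label changes $i\to i+1$ minus the number of its changes $i\to i-1$. The integer $\nu(\Gamma)$ is a homotopy invariant, since every other point has a neighborhood that meets at most two of the $D_i$.

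Let $\xi$ be the flat unitary line bundle with holonomy $\ii^{\nu}$, and let
\[
M=\varpi^*(L\otimes\xi).
\]
In cases II and III these bundles extend flatly across a triple point. In case I we extend each of $\xi$, $\xi^{-1}$ and $M$ over $P_\pm$, by declaring regular the holomorphic sections of norm $O(|z|^{-1/4})$. Since $\nu$ is $+1$ around one of $P_\pm$ and $-1$ around the other, $\xi$ then has degree $0$ and $M$ has degree $2g-1$. In every case, $M$ has degree equal to the genus minus one on each component of $\hX$.

Finally, let $\dv(x_i)^+$ be the lift of $\dv(x_i)$ to the $+$ sheet, and put
\[
\cT=\varpi^*\cO(m)\otimes\cO\Big(-\sum_id_i\dv(x_i)^+\Big).
\]
Write $x^d=x_1^{d_1}x_2^{d_2}x_3^{d_3}$, and let $\hat u=\pm u_i$ on the $\pm$ sheet over $D_i$. By Definition \ref{triple}, $e^{\hat u}|f|/|x^d|^{1/2}$ is a smooth flat norm on the sections $f$ of $\cT$. So $\cT$ has degree $0$ on each component of $\hX$.

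\subsection{Asymptotics of the partition function}

At a zero $P$ of $x_i$, let
\[
U_i(P)=\lim_{\cdot\to P}\Big(2u_i+\log\Big|\frac{x_i^{d_i}}{x_j^{a_l}x_l^{a_j}}\Big|\Big).
\]
Counting zeros with multiplicity, set
\begin{equation}\label{F}
F=\frac14\sum_{i=1}^3\Big[(a_1a_2+a_2a_3+a_3a_1+a_ja_l)\log A_i-d_i\sum_{P\in\dv x_i}U_i(P)\Big].
\end{equation}

\begin{theorem}\label{main}
For all positive periodic weights and all positive integers $a_1,a_2,a_3$, as $N\to\infty$,
\begin{equation}\label{mainformula}
Z_N=C_N\,e^{N^2F}\,\frac{\Theta_X(L\otimes\xi)\,\Theta_X(L\otimes\xi^{-1})}{\Theta_X(L)^2}\,
\frac{\Theta_{\hX}(M\otimes\cT^N)}{\Theta_{\hX}(M)}\,\big(1+O(\varepsilon_N)\big).
\end{equation}
All the theta factors are bounded above and below by positive constants independent of $N$. The factor $C_N$ and the error $\varepsilon_N$ are as follows, for some $c>0$:
\[
\renewcommand{\arraystretch}{1.4}
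\begin{array}{l|c|c}
 & C_N&\varepsilon_N\\ \hline
\text{case \rm I}& e^{\zR'(-1)}\big(\frac{16}{3N}\big)^{1/12}\fr^{-1/8}&N^{-1}\\
\text{case {\rm II} or {\rm III}, no triple point}&1&e^{-cN}\\
\text{case {\rm II} or {\rm III}, a triple point with }k=4&1&N^{-1/2}\\
\text{case {\rm II} or {\rm III}, a triple point with }k=6&F_{\mathrm{GUE}}(0)&N^{-1/3}
\end{array}
\]
Here $F_{\mathrm{GUE}}$ is the Tracy--Widom distribution function.
\end{theorem}

The weights enter \eqref{mainformula} only through $\det\mathsf K$ and $L$. In particular, two weightings with the same polynomial $\det\mathsf K$ have partition functions whose ratio stays bounded. The theorem concerns fixed weights and fixed proportions. We do not claim uniformity near the transitions between the cases.

\begin{remark}
Here are three examples.

(i) For uniform weights and $p=1$, the three double poles determine $Q$. One finds $\fr^{3/2}=16ma_1a_2a_3/(3d_1d_2d_3)$, so that $C_N=e^{\zR'(-1)}\big(d_1d_2d_3/(Nma_1a_2a_3)\big)^{1/12}$. This agrees with MacMahon's formula for all proportions. The proof uses only the case $a_1=a_2=a_3$.

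(ii) The $2\times2$ periodic model of \cite{Ch}, with parameter $\alpha\in(0,1)$, has $p=2$, $a_i=1$ and $g=0$. In the notation of that paper, $2|\re\phi|$ on the three components of $\{\re\phi\neq0\}$ is an equilibrium triple, with triple points $r_\pm$. A M\"obius map sends one component to the sector $|\arg t|<\pi/3$, with poles at $e^{\pm\ii\theta_0}$, where $\cos\theta_0=(1+\alpha)/(2\sqrt{1-\alpha+\alpha^2})$. Hence $\fr^{3/2}=4\cos\frac{3\theta_0}2$, and
\[
Z_N=e^{\zR'(-1)}\Big(\frac{4}{3N\cos(3\theta_0/2)}\Big)^{1/12}e^{N^2F}\big(1+O(N^{-1})\big).
\]

(iii) For the $3\times3$ periodic family of \cite{Kui,vHK}, $X=\C/(\Z+\tau\Z)$, $a_i=1$, and the $x_i$ have triple zeros at $\frac16,\frac12,\frac56$. The $u_i$ are three times the Green functions of the vertical annuli of width $\frac13$ centered at these points. This is case II without a triple point, and $\cT$ has order two. So $Z_Ne^{-N^2F}$ converges exponentially fast along even $N$ and along odd $N$.
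\end{remark}

\subsection{Outline of the rest of the paper}

Section \ref{sec:eq} proves Propositions \ref{existence} and \ref{regimes}, and shows that the theta factors do not vanish. Section \ref{sec:exact} gives the exact formula for $Z_N$. The local models are constructed in Section \ref{sec:local} and used in Section \ref{sec:descent}. This yields \eqref{mainformula} up to a quadratic form in the $a_i$ and three absolute constants, which are identified in Section \ref{sec:const}.

\section{The equilibrium triple}\label{sec:eq}

\subsection{Proof of Proposition \ref{existence}}

Let $\mathbb Y\subset\R^3$ be the union of the three non-negative coordinate half-axes, and let $b_i(u)=u_i-u_j-u_l$. For $u\in H^1(X;\mathbb Y)$ we have $|\nabla u|^2=|\nabla b_i(u)|^2$ almost everywhere. Let $\mu_i$ be the measure $\pi d_i\dv(x_i)$, of mass $\pi pd_i$. Let $\mu_i^\epsilon$ be smooth, positive, conjugation invariant measures of the same mass, supported within distance $\epsilon$ of the zeros of $x_i$. We minimize
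\[
J(u)=\int_X|\nabla u|^2-2\sum_i\int_Xb_i(u)\,d\mu_i^\epsilon,\qquad u\in H^1(X;\mathbb Y).
\]
Two components of any competitor, say $u_2$ and $u_3$, each vanish on at least half of $X$. By the Poincar\'e inequality, the second term of $J$ is then $2\pi p(d_2+d_3-d_1)\bar u_1+O(\|\nabla u\|_2)$, where $\bar u_1\ge0$ is the mean. Since $d_2+d_3-d_1=2a_1>0$, $J$ is coercive and has a minimizer. Reflecting the half of $X$ that contributes less to $J$ gives a symmetric minimizer $u^\epsilon$.

Let $\varphi\ge0$ be smooth and let $t\downarrow0$. We compare $u^\epsilon$ with two competitors. The first replaces $u_i^\epsilon$ by $(u_i^\epsilon-t\varphi)_+$. The second moves $u^\epsilon$ a distance $t\varphi$ towards the $i$th end of $\mathbb Y$; this raises $b_i$ by $t\varphi$ and lowers $b_j$ and $b_l$ by at most $t\varphi$. We obtain
\begin{equation}\label{EL}
-\Delta u^\epsilon_i\le\mu_i^\epsilon,\qquad -\Delta b_i(u^\epsilon)\ge\mu_i^\epsilon-\mu_j^\epsilon-\mu_l^\epsilon .
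\end{equation}
Varying by diffeomorphisms of $X$ shows that $Q^\epsilon=\sum_i(2\partial u_i^\epsilon)^2$ is holomorphic off the supports of the $\mu_i^\epsilon$. Also $|Q^\epsilon|=|\nabla u^\epsilon|^2$ almost everywhere.

\emph{The limit $\epsilon\to0$.} The measure $\Delta u_i^\epsilon+\mu_i^\epsilon$ is positive and has fixed mass, so the functions $u_i^\epsilon-\bar u_i^\epsilon$ are precompact in $L^1$. Suppose that $\bar u_1^\epsilon\to\infty$ along a sequence. Then $u_2^\epsilon$ and $u_3^\epsilon$ vanish off a set of small measure, so they tend to $0$ in $L^1$. By \eqref{EL}, a limit $w$ of $u_1^\epsilon-\bar u_1^\epsilon$ satisfies
\[
\Delta w+\mu_1\ge0,\qquad \Delta w+\mu_1\ge\pm(\mu_2-\mu_3).
\]
As $\mu_2$ and $\mu_3$ are mutually singular, this forces $d_1\ge d_2+d_3$, which is false. So all the means are bounded.

Off $\cZ$ the $u_i^\epsilon$ are subharmonic, hence locally bounded. Caccioppoli's inequality bounds their energy locally. This bounds $Q^\epsilon$, and with it the Lipschitz constants. Along a subsequence, $u^\epsilon\to u$ and $Q^\epsilon\to Q$ locally uniformly off $\cZ$, and \eqref{EL} passes to the limit on $X$.

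Near a zero of $x_i$, the second inequality shows that $b_i(u)\to+\infty$. So $b_i(u)=u_i$ there, and $-\Delta u_i=\mu_i$. In the same way $u_i$ is harmonic on $D_i$. This proves (a). We have $Q=(2\partial u_i)^2$ on $D_i$, so $Q\not\equiv0$. On an open set where $u=0$, Caccioppoli's inequality would give $Q=0$. Hence $\bigcup D_i$ is dense.

\emph{Proof of (b).} Consider first a zero of $u$ at which $Q\ne0$, and a disc around it in a coordinate $s$ with $Q=ds^2$. On a component of $D_i$ in this disc, $u_i=\pm\re s+\mathrm{const}$. By continuity, the component is the whole circular segment on which this function is positive. These segments are disjoint, omit $0$, and have dense union. So they are the two half-discs, and $\sum u_i=|\re s|$. Their labels differ because $b_i(u)$ is superharmonic.

Now consider a zero of $u$ at which $Q$ vanishes to order $k-2$. Choose $z$ with $Q=(dz^{k/2})^2$. By what precedes, $u$ is constant on each ray $\re z^{k/2}=0$, hence zero there. So $\sum u_i=|\re z^{k/2}|$ near these rays, with different labels on the two sides. The identity extends to each whole sector by harmonic continuation. \qed

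\subsection{Proof of Proposition \ref{regimes}}

Let $n=\#\cZ$. Then $Q$ has $4g-4+2n$ zeros. The real locus meets $\{u=0\}$ in finitely many points. Indeed, the two sides of a real arc carry the same label, so the arc cannot be an interface. Elsewhere on the real locus the normal derivative of $u$ vanishes. Hence $Q\ge0$ along the real locus and its real zeros have even order. At a real zero of $u$, the real locus bisects two opposite sectors.

Call a real point a \emph{fold} if the restriction of $u$ to the real locus is not locally injective there. A fold is a zero of $Q$. A locally injective path in the tree $\mathbb Y$ is a geodesic. So each inner oval contains at least two folds. Each of the $n-3$ arcs of $O_0$ between consecutive zeros of the same $x_i$ contains at least one. These folds account for $4g+2n-6$ zeros, and exactly two zeros remain. There are three possibilities:
\begin{itemize}
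\item[(1)] a pair of non-real simple zeros;
\item[(2)] one more real double zero;
\item[(3)] one of the folds is a zero of order four.
\end{itemize}

Every triple point is a zero of $Q$. A double zero that is a fold is not a triple point: if $u$ vanishes there, symmetry gives the labels $(i,j,i,j)$. In (1), the simple zeros cannot lie in any $D_i$, where $Q$ is a square. So they have $k=3$ and are triple points. This is case I, and the genus follows from the Riemann--Hurwitz formula. In (2), if the extra zero is a triple point, symmetry gives the labels $(i,j,l,j)$. In (3), $u$ vanishes at the fold, since otherwise it would be monotone there along the real locus. Symmetry then gives the labels $(i,j,l,i,l,j)$.

We next show that
\begin{equation}\label{nuO}
\begin{gathered}
|\nu(O)|\le1\text{ for every inner oval }O,\\
\text{with equality for at most one of them, and for none in case I.}
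\end{gathered}
\end{equation}
We compute $\nu(O)$ on a nearby parallel curve. It changes label $k/2$ times near each zero of $u$ on $O$, and $Q$ has order $k-2$ at that point. Between consecutive zeros of $u$ there is a maximum of some $u_i$, where $Q$ has order at least $2$. So the total order of $Q$ on $O$ is at least twice the number of label changes. That total order is $4$, except for at most one oval in (2) or (3), where it is $6$. This proves \eqref{nuO}.

Each label change exchanges the $+$ and $-$ sheets, so $\hX$ has monodromy $(-1)^\nu$. In (2) and (3), $\nu$ vanishes around the triple point, if there is one. It is then a conjugation invariant homomorphism on $H_1(X)$. This group is generated by the inner ovals and by cycles that are reversed by conjugation. So we are in case II if one inner oval has $\nu=\pm1$, and in case III otherwise. \qed

\subsection{The theta factors do not vanish}

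Let $V=\{v\in\C^3:v_1+v_2+v_3=0\}$ and $\ell_i=\{v\in V:v_i=0\}$. We define a flat line bundle $\cS$ on $\hX$, away from the points over the triple points. Over $D_i$, its fibre is $V/\ell_i$ on the $+$ sheet and $\ell_i$ on the $-$ sheet. Across a boundary between $D_i$ and $D_j$, we glue by the projections $\ell_j\to V/\ell_i$ and $\ell_i\to V/\ell_j$. These maps preserve integral generators up to sign. So $\cS$ is real and unitary, with holonomy $\pm1$.

Near such a boundary, $\varpi_*\cS=\ell_j\oplus\ell_i=V$. Start with the coordinates $(v_1,v_2)$ at a boundary between $D_1$ and $D_2$, and continue them across $D_2$, $D_3$ and $D_1$ in turn:
\[
(v_1,v_2)\to(-v_3,v_2)\to(-v_3,-v_1)\to(v_2,-v_1).
\]
The result is a rotation through a right angle. Hence $\varpi_*\cS=\xi\oplus\xi^{-1}$ orthogonally, and $\cS\cong\varpi^*\xi$. With our extension rule at $P_\pm$, this gives
\begin{equation}\label{split}
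M=\varpi^*L\otimes\cS,\qquad\varpi_*M=(L\otimes\xi)\oplus(L\otimes\xi^{-1}).
\end{equation}

\begin{lemma}\label{nonvanishing}
For every $\chi$ in the closure of $\{\cT^N:N\ge0\}$ in $\mathrm{Pic}^0(\hX)$, the bundle $M\otimes\chi$ has no nonzero section.
\end{lemma}

\begin{proof}
Conjugation lifts to $\hX$ preserving the $\pm$ sheets, and the lifts of the ovals are real ovals. Both $M$ and $\cT$ are real. The degree of $\cT$ is even on each lift of an inner oval. This is a closed condition on real classes, so the same holds for $\chi$.

If $\nu(O)=0$, then $O$ has two lifts. On each of them $\cS$ is trivial and $\varpi^*L$ has odd degree. If $\nu(O)=\pm1$, then $O$ has one lift. On it $\varpi^*L$ has even degree, and $\cS$ has holonomy $-1$, the square of the rotation above. So $M\otimes\chi$ has odd degree on every lift of an inner oval.

By \eqref{nuO}, the number of these lifts is $2g$ in case I, $2g-1$ in case II, and $g$ on each component in case III. On each component $Y$, it therefore equals $g(Y)$. A real section that is nonzero on $Y$ would have at least $g(Y)$ zeros there, whereas the degree is $g(Y)-1$. Since the space of sections is spanned by real ones, it is zero.
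\end{proof}

By compactness and \eqref{split}, this proves the assertion about the theta factors in Theorem \ref{main}.

\section{An exact formula for $Z_N$}\label{sec:exact}

Let $G_N$ be the rank two bundle on $\PP^2_\Z$ defined by
\[
G_N=\ker\Big(\bigoplus_i\cO(Na_i)\to\cO(Nm),\quad(f_i)\mapsto\sum_ix_i^{Nd_i}f_i\Big),
\]
and let $E_N=G_N\otimes L$ on $X$. Setting $v_i=x_i^{Nd_i}f_i$ identifies $E_N$ with the sheaf of those sections $v$ of $V\otimes L(Nm)$ for which each $v_i$ is divisible by $x_i^{Nd_i}$.

Fix a metric $h$ on $L$. On $L(Nm)$, off $\cZ$, we use the norm $|\cdot|_*=|\cdot|_h/|x^d|^{N/2}$. Consider smooth families of Hermitian forms on $V$ of the type
\[
q=e^{\varphi}|v_1|^2+e^{-\varphi}|v_2+\gamma v_1|^2,\qquad\varphi,\gamma:X\setminus\cZ\to\R .
\]
These are the real positive forms of determinant $1$. Put $|\nabla q|^2=|\nabla\varphi|^2+e^{-2\varphi}|\nabla\gamma|^2$. This is the energy density of a map to the hyperbolic plane, so it is unchanged when the $v_i$ are permuted.

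Call $q$ \emph{admissible} if, near the zeros of $x_i$,
\[
q=e^{2Nu_i}|v_i|^2+e^{-2Nu_i}|v_j|^2,
\]
with $j=2$ for $i=1$ and $j=1$ otherwise. Then $H_q=q\otimes|\cdot|_*^2$ is a smooth metric on $E_N$.

\begin{proposition}\label{exact}
For every admissible $q$ and every $N\ge1$,
\[
\log Z_N^2=\log\frac{\cD(E_N,H_q)}{\cD(L,h)^2}+2N^2\widetilde F+\frac1{4\pi}\int_X\big(|\nabla q|^2-4N^2|\nabla u|^2\big).
\]
Here $\widetilde F-F$ is a quadratic form in $(a_1,a_2,a_3)$ whose coefficients depend only on the weights.
\end{proposition}

\begin{proof}
\emph{Step 1: integral generators.} For a vector bundle $G$ on $\PP^2_\Z$, the resolution $\mathsf K:\cW\to\cB$ gives
\[
\lambda(G\otimes L)\cong\det R\Gamma(\PP^2,G\otimes\cB)\otimes\det R\Gamma(\PP^2,G\otimes\cW)^{-1}.
\]
The right side is the complexification of a free $\Z$-module of rank one. Let $\sigma(G)$ be a generator. Up to sign, $\sigma$ is multiplicative in exact sequences defined over $\Z$ \cite{KM}.

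The cohomology of $G_N\otimes\cB$ is concentrated in degree $1$, because the three removed corners are disjoint. There it is the free module on the black triangles of the hexagon. The same holds for $G_N\otimes\cW$ and the white triangles. The map induced by $\mathsf K$ is the Kasteleyn matrix, which is invertible since $Z_N>0$. So $E_N$ has no cohomology, $\sigma(G_N)=\pm Z_N\cdot1$, and
\begin{equation}\label{ZQ}
\log Z_N^2=\log\cD(E_N,H_q)+\log\|\sigma(G_N)\|^2 .
\end{equation}

\emph{Step 2: line bundles.} Normalize $\sum|x_i|^2=1$. This gives $\cO(1)$ the Fubini--Study metric, with Chern form $\omega$. Let $\Pi(n)=\log\|\sigma(\cO(n))\|^2$, so that $\Pi(0)=-\log\cD(L,h)$. Consider the complexes
\[
\cO(n-1)\to\cO(n)^2\to\cO(n+1),\qquad\cO(-Na_1)\to G_N\xrightarrow{\,f_1\,}\cO(Na_1).
\]
The first is the Koszul complex of $x_2,x_3$. In the second, the left map is $f\mapsto(0,x_3^{Nd_3}f,-x_2^{Nd_2}f)$.

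Both complexes are exact except for a cokernel supported at $(1:0:0)$, which is not on the curve. The cokernels are $\cO/(x_2,x_3)$ and $\cO/(x_2^{Nd_2},x_3^{Nd_3})$, of lengths $1$ and $N^2d_2d_3$. After tensoring with a cokernel, $\mathsf K$ is block triangular, with diagonal blocks of determinant $\pm A_1$. So in both complexes $\sigma$ is multiplicative up to the factor $A_1^{\pm\mathrm{length}}$, with a fixed sign in the exponent.

Apply (Q2) and (Q1) to the first complex tensored with $L$. The induced metrics on its two ends are the Fubini--Study ones multiplied by $(|x_2|^2+|x_3|^2)^{\pm1}$. In (Q1) the terms with $c_1(L,h)$ and $c_1(TX)$ therefore cancel. It follows that $\Pi(n+1)-2\Pi(n)+\Pi(n-1)$ is a constant $c_\Pi$ that depends only on the weights. Hence
\begin{equation}\label{Pi}
\Pi(n)+\Pi(-n)=-2\log\cD(L,h)+c_\Pi n^2 .
\end{equation}

\emph{Step 3: the energy.} Put $\rho=\log|x_2^{d_2}x_3^{d_3}/x_1^{d_1}|$ and $\psi=\varphi-N\rho$. By admissibility, $\psi$ is smooth on $X$. In the second complex, $H_q$ induces on $L(\mp Na_1)$ the Fubini--Study metric multiplied by $e^{\mp\psi}$. The second fundamental form has $|\beta|^2=\frac14e^{-2\varphi}|\nabla\gamma|^2$. So (Q1) and (Q2) give
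\[
\log\|\sigma(G_N)\|^2=\Pi(Na_1)+\Pi(-Na_1)\pm2N^2d_2d_3\log A_1+\mathcal E,
\]
where
\[
\mathcal E=2Na_1\int\psi\,\omega+\frac1{4\pi}\int\big(|\nabla\psi|^2+e^{-2\varphi}|\nabla\gamma|^2\big).
\]
Let $X_\epsilon$ be $X$ with discs of radius $\epsilon$ around $\cZ$ removed. On it $\Delta\rho\,d^2z=-4\pi a_1\omega$, so Green's formula gives
\[
4\pi\mathcal E=\lim_{\epsilon\to0}\Big[\int_{X_\epsilon}|\nabla q|^2-N^2\int_{X_\epsilon}|\nabla\rho|^2-2N\oint_{\partial X_\epsilon}\psi\,\partial_n\rho\Big].
\]
Let $s_1=1$ and $s_2=s_3=-1$. Near a zero of $x_i$ we have $\psi=N(2s_iu_i-\rho)$. There, per unit of multiplicity, $\oint\partial_nu_i\to\pi d_i$ and $\oint\partial_n\rho\to2\pi s_id_i$. Apply Green's formula to $\int|\nabla\rho|^2$ and to $\int|\nabla u_i|^2$. The interfaces contribute nothing, since $u_i=0$ on them. The result is
\[
\mathcal E=\frac1{4\pi}\int\big(|\nabla q|^2-4N^2|\nabla u|^2\big)-N^2\Big[\sum_i\frac{d_i}2\sum_{P\in\dv x_i}(2u_i-s_i\rho)(P)+a_1\int\rho\,\omega\Big].
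\]
Both $(2u_i-s_i\rho)(P)-U_i(P)$ and $\int\rho\,\omega$ are linear in $(a_1,a_2,a_3)$, with coefficients depending only on the curve. Together with \eqref{ZQ} and \eqref{Pi}, this proves the proposition.
\end{proof}

\section{Local models}\label{sec:local}

Divide the $\zeta$-plane into $k$ sectors, bounded by the rays $\re\zeta^{k/2}=0$. Label them counterclockwise, starting at the positive axis, by $(1,2,3)$, $(1,2,3,2)$ or $(1,2,3,1,3,2)$. Let $\mathcal N$ be the Hermitian bundle on $\C\setminus\{0\}$ that equals $V/\ell_i\oplus\ell_i$ over a sector with label $i$. The two summands have norms multiplied by $e^{\pm|\re\zeta^{k/2}|}$, and they are glued as in the definition of $\cS$.

Let $\Omega$ be the region between the bisectors of two adjacent sectors, with labels $i$ and $j$. Over $\Omega$ we have $\mathcal N=V$, and
\begin{equation}\label{coords}
(e^{s}v_i,\,e^{-s}v_j),\qquad s=\pm\zeta^{k/2},\quad\re s>0\text{ on the side labelled }i,
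\end{equation}
are holomorphic unitary coordinates. Put $(\mu,\delta)=(\frac14,\frac32)$ if $k=3$, and $(\mu,\delta)=(0,1)$ if $k=4$ or $6$.

\begin{lemma}\label{local}
There are an orthogonal holomorphic frame $e_\pm$ of $\mathcal N$ with $|e_\pm|=|\zeta|^{\pm\mu}$, and an entire frame $y_\pm$ of $V$, such that in each region $\Omega$, in the coordinates \eqref{coords},
\[
y_\pm=e_\pm+O(|\zeta|^{\pm\mu-\delta}),\qquad\zeta\to\infty .
\]
Each derivative of the error gains a factor $|\zeta|^{-1}$.
\end{lemma}

\begin{proof}
\emph{The case $k=3$.} Let $\varsigma=e^{-2\pi\ii/3}$ and $\kappa=(3/2)^{2/3}$. The vector
\[
y=\big(\Ai(\kappa\zeta),\ \varsigma\Ai(\varsigma\kappa\zeta),\ \varsigma^2\Ai(\varsigma^2\kappa\zeta)\big)
\]
lies in $V$, and its $i$th entry is recessive in the $i$th sector. The vectors $y$ and $y'$ form a frame, since their Wronskian is a nonzero constant. For $0\le\arg\zeta\le2\pi/3$, their coordinates \eqref{coords} are constant multiples of $\zeta^{-1/4}(1,-\ii)$ and $\zeta^{1/4}(1,\ii)$, up to relative errors $O(\zeta^{-3/2})$. The other regions follow by rotation. On a bisector, the coordinates of the two adjacent regions differ from the gluing of $\mathcal N$ only by exponentially small terms. So the leading terms define global sections $e_-$ and $e_+$ of $\mathcal N$, after normalization.

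\emph{The case $k=4$.} Take
\[
y_+=e^{-\zeta^2}(1,0,-1),\qquad y_-=e^{\zeta^2}\Big(-\tfrac12\erfc(\sqrt2\zeta),\ 1,\ -\tfrac12\erfc(-\sqrt2\zeta)\Big).
\]
The coordinates are $(e^{\zeta^2}v_1,e^{-\zeta^2}v_2)$ in the right half-plane and $(-e^{\zeta^2}v_3,e^{-\zeta^2}v_2)$ in the left one. In both, $y_+=(1,0)$ and $y_-=(O(\zeta^{-1}),1)$.

\emph{The case $k=6$.} In the six regions $\Omega$, starting from $0<\arg\zeta<\pi/3$, use the coordinates
\[
(v_1,v_2),\ (-v_3,v_2),\ (-v_3,-v_1),\ (-v_3,-v_1),\ (-v_3,v_2),\ (v_1,v_2).
\]
Let $Y$ be the matrix whose rows are these coordinates of $y_+$ and $y_-$. We need $Y=(I+O(\zeta^{-1}))e^{-\zeta^3\sigma_3}$, where $\sigma_3=\operatorname{diag}(1,-1)$. The frame is entire exactly when $Y$ is bounded at $0$ and has the jumps
\[
\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad\begin{pmatrix}1&-1\\0&1\end{pmatrix},\quad\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\-1&1\end{pmatrix}
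\]
on the outward rays with arguments $\frac\pi3,\frac{2\pi}3,\frac{4\pi}3,\frac{5\pi}3$. Pass to the variable $\ii(3/4)^{1/3}\zeta$ and conjugate by $\sigma_3$. We obtain the Riemann--Hilbert problem for the Hastings--McLeod solution of Painlev\'e II, at parameter $0$. It is solvable because that solution has no real poles \cite{HM,CK}. Since $\det Y\equiv1$, its rows give a frame.

In all three cases the expansions hold in slightly larger sectors. Cauchy's estimates then give the bounds on the derivatives.
\end{proof}

\section{Steepest descent for the metric}\label{sec:descent}

Choose small disjoint discs $\{|z|\le2r\}$ around the triple points, in the coordinates of Definition \ref{triple}(b). Take $h$ and the conformal metric of $X$ to be flat on them. On each disc, $L(Nm)$ then has a holomorphic frame with $|\cdot|_*=1$. We write $\zeta=N^{2/k}z$ and $R=N^{2/k}r$.

\subsection{The model determinant}

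Fix a smooth radial function $\Lambda$ equal to $\log|z|$ for $|z|\ge1$, and let $\Lambda_r(z)=\log r+\Lambda(z/r)$. For a flat unitary line bundle $\chi$ on $\hX$, the bundle $\varpi_*(M\otimes\chi)$ has the metric obtained by summing over the two sheets.

In case I this metric is singular at $P_\pm$. Near these points it has an orthogonal holomorphic frame with norms $|z|^{\pm1/4}$, unique up to phases. We keep this frame orthogonal and change its norms to $e^{\pm\Lambda_r/4}$. In cases II and III we make no change. Let $\cD_0(\chi)$ be the determinant of $\varpi_*(M\otimes\chi)$ in the resulting \emph{model metric}.

\begin{lemma}\label{model}
There is an absolute constant $c_0>0$ such that
\[
\frac{\cD_0(\chi)^{1/2}}{\cD(L,h)}=\frac{\Theta_X(L\otimes\xi)\Theta_X(L\otimes\xi^{-1})}{\Theta_X(L)^2}\,\frac{\Theta_{\hX}(M\otimes\chi)}{\Theta_{\hX}(M)}\times
\begin{cases}c_0(r/\fr)^{1/8}&\text{in case {\rm I}},\\1&\text{otherwise.}\end{cases}
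\]
\end{lemma}

\begin{proof}
Let $\chi$ vary in $\mathrm{Pic}^0(\hX)$, using the Poincar\'e bundle with its canonical fibrewise flat metric. A translation of $\mathrm{Pic}^0(\hX)$ tensors this family with a fixed flat unitary bundle. Locally over $X$, this changes the direct image and its model metric by an isometry. So the Chern--Weil forms in (Q3) are translation invariant, and so is the curvature of $\lambda$.

Now $\cD_0(\chi)$ is the squared norm of the canonical section of $\lambda^{-1}$, whose divisor is the theta divisor. The function $\Theta_{\hX}(M\otimes\chi)^2$ is the squared norm of the same section in another metric with invariant curvature. An exact invariant form on a torus is zero. So the logarithm of their ratio is pluriharmonic, and hence constant. The same argument on $X$ shows that $\cD(L\otimes\chi')/\Theta_X(L\otimes\chi')^2$ does not depend on the flat unitary bundle $\chi'$.

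It remains to treat trivial $\chi$, where we use the orthogonal splitting \eqref{split}. In cases II and III the claim follows at once.

In case I, name the triple points so that $\xi$ is generated at $P_+$ by a section of norm $|z|^{1/4}$. Let $\mathcal G$ be minus the Green function with pole $P_+$, extended to $X$ as an odd function under conjugation. The singular flat metrics of $\xi^{\pm1}$ are $e^{\pm\mathcal G/2}$ times smooth flat ones. The model metric replaces $\mathcal G$ by the function $\mathcal G_r$, in which $\log|z|$ is changed to $\Lambda_r$ near $P_\pm$. By (Q1), this lowers the sum of the two log-determinants by $\frac1{16\pi}\int_X|\nabla\mathcal G_r|^2$; the linear terms cancel. Green's formula and the mean value property give $\int_X|\nabla\mathcal G_r|^2=4\pi\log(\fr/r)+\mathrm{const}$, with an absolute constant.
\end{proof}

\subsection{The choice of $q$}

Choose smooth functions $\tau_i:D_i\to[0,1]$, independent of $N$, as follows.
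\begin{itemize}
\item Near the boundary points that are not triple points, $\tau_i=0$ if the neighboring label is $i+1$, and $\tau_i=1$ if it is $i+2$.
\item Near each zero of $x_i$, $\tau_i$ is the constant $0$ or $1$ required for admissibility below.
\item In the discs around the triple points, $\tau_i$ is a function of $\arg z$ that is fixed once and for all for each $k$, up to relabelling. It is constant in any sector whose two neighbors have the same label.
\end{itemize}
On $D_i$, put
\begin{equation}\label{q}
q=e^{2Nu_i}|v_i|^2+e^{-2Nu_i}|v_{i+1}+\tau_iv_i|^2 .
\end{equation}
Near a boundary between $D_i$ and $D_j$, this equals $e^{2N(u_i-u_j)}|v_i|^2+e^{-2N(u_i-u_j)}|v_j|^2$, which is smooth. In the disc around a triple point, $q$ is a fixed function of $\zeta$. We modify it in $|\zeta|<1$, in a fixed way, to make it smooth. Then $q$ is admissible.

Where \eqref{q} holds, $|\nabla q|^2=4N^2|\nabla u|^2+e^{-4Nu_i}|\nabla\tau_i|^2$. Outside the discs, $\nabla\tau_i$ has compact support in $D_i$. Inside them, the excess is integrable in the $\zeta$-plane with an exponentially small tail. Therefore
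\begin{equation}\label{excess}
\frac1{4\pi}\int_X\big(|\nabla q|^2-4N^2|\nabla u|^2\big)=\sum_{\text{triple points}}c'_k+O(e^{-cN}),
\end{equation}
with absolute constants $c'_k$.

On $D_i$, send $v$ to the pair formed by its class in $V/\ell_i$ and by the vector of $\ell_i$ whose $(i+1)$st entry is $v_{i+1}+\tau_iv_i$. Away from the triple points, this defines a smooth isomorphism
\[
\mathcal I:E_N\to\varpi_*(M\otimes\cT^N).
\]
At $\cZ$, the divisibility conditions defining $E_N$ are exactly those defining $\cT^N$. Where \eqref{q} holds, $\mathcal I$ is an isometry for the metric summed over the sheets. It is holomorphic except for a term of norm $e^{-2Nu_i}|\bar\partial\tau_i|$. Outside the discs $|z|<r$, this term and all its derivatives are exponentially small.

\subsection{Comparison with the model}

In the disc around a triple point, the target of $\mathcal I$ is the bundle $\mathcal N$ of Section \ref{sec:local}. For $t\ge1$, let $\mathfrak g_t$ be the metric in which the frame $y_\pm$ of Lemma \ref{local} is orthogonal, with norms $e^{\pm\mu\Lambda_t(\zeta)}$. Let $\eta$ be a fixed smooth cutoff function of $\zeta/R$, equal to $1$ for $|\zeta|\le R$ and to $0$ near $|\zeta|=2R$ and beyond. Define
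\[
H'=\eta\,\mathfrak g_1+(1-\eta)H_q,\qquad H''=\eta\,\mathfrak g_R+(1-\eta)H_q
\]
in these discs, and $H'=H''=H_q$ elsewhere.

\emph{From $H_q$ to $H'$.} In each region $\Omega$, the map $\mathcal I$ differs from the coordinates \eqref{coords} by exponentially small terms. So Lemma \ref{local} gives $H_q=\mathfrak g_1(1+O(|\zeta|^{-\delta}))$, with the corresponding bounds on derivatives. The metric $\mathfrak g_1$ is flat for $|\zeta|>1$. Along the linear path from $H_q$ to $H'$, the integrand of (Q1) is therefore $O(|\zeta|^{-2-2\delta})\,d^2\zeta$. For $|\zeta|\le R$ it does not depend on $N$. Each triple point thus contributes $c''_k+O(R^{-2\delta})$ to $\log\cD(H_q)-\log\cD(H')$, with $c''_k$ absolute.

\emph{From $H'$ to $H''$.} These metrics differ only in $|\zeta|\le R$, where both are diagonal in the frame $y_\pm$. By (Q1), each triple point contributes to $\log\cD(H')-\log\cD(H'')$ the amount
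\[
2\cdot\frac{(2\mu)^2}{8\pi}\int_{|\zeta|\le R}\big(|\nabla\Lambda_R|^2-|\nabla\Lambda_1|^2\big)=-2\mu^2\log R .
\]

\emph{From $H''$ to the model.} Let $\Psi$ be the holomorphic map $y_\pm\mapsto e_\pm$. On $|\zeta|\le R$ it is an isometry from $H''$ to the model metric, because $\Lambda_R(\zeta)=\Lambda_r(z)+\frac2k\log N$. On $r\le|z|\le2r$ we have $\mathcal I\Psi^{-1}=1+O(R^{-\delta})$, with the same bound for all derivatives in $z$.

Glue these maps to $\eta\Psi+(1-\eta)\mathcal I$, and make the result unitary by polar decomposition. We obtain an isometry from $(E_N,H'')$ to the model bundle $\varpi_*(M\otimes\cT^N)$. Under it, the two $\bar\partial$-operators differ by $O(\varepsilon_N)$ in every $C^n$ norm. Indeed, $R^{-\delta}$ is of order $N^{-1}$, $N^{-1/2}$, $N^{-1/3}$ for $k=3,4,6$, and the error is exponentially small if there is no triple point.

The model bundles lie in a compact family. By Lemmas \ref{nonvanishing} and \ref{model}, $\cD_0(\cT^N)$ is bounded below. So (Q3) gives
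\[
\cD(E_N,H'')=\cD_0(\cT^N)\big(1+O(\varepsilon_N)\big).
\]

Combine these three comparisons with Proposition \ref{exact} and \eqref{excess}. Writing $c_k=c'_k+c''_k$, we get
\[
\log Z_N^2=\log\frac{\cD_0(\cT^N)}{\cD(L,h)^2}+2N^2\widetilde F+\sum_{\text{triple points}}\big(c_k-2\mu^2\log R\big)+O(\varepsilon_N).
\]
In case I, the logarithmic terms sum to $-\frac14\log(rN^{2/3})$, and the dependence on $r$ cancels against Lemma \ref{model}. We have proved \eqref{mainformula} with $\widetilde F$ in place of $F$, and with the four values of $C_N$ replaced by
\begin{equation}\label{almost}
K_3\,\fr^{-1/8}N^{-1/12},\qquad1,\qquad K_4=e^{c_4/2},\qquad K_6=e^{c_6/2},
\end{equation}
where $K_3,K_4,K_6$ are positive absolute constants.

\section{Identification of the constants}\label{sec:const}

\subsection{The free energy}

The positivity of all three $a_i$ was used only to construct an equilibrium triple. So everything above also applies when $a_3=0$ and $a_1,a_2>0$, provided we exhibit a triple. Let
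\[
w=T+\tfrac12\log\big|x_1^{a_2}x_2^{a_1}/x_3^{a_1+a_2}\big|
\]
with $T$ large. Then $\{w<0\}$ consists of small discs around the zeros of $x_1$ and $x_2$. Take $u_3=\max(w,0)$. For $i=1,2$, take $u_i=-w$ on the discs around the zeros of $x_i$, and $u_i=0$ elsewhere. This is an equilibrium triple.

The hexagon is now a parallelogram with a single tiling, so $Z_N=A_3^{N^2a_1a_2}$. Hence $\widetilde F=a_1a_2\log A_3$. On the other hand,
\[
U_1=-2T-a_1\log|x_2/x_3|,\qquad U_2=-2T-a_2\log|x_1/x_3|,\qquad U_3=2T .
\]
The product of $|x_j/x_l|$ over the zeros of $x_i$ is $A_l/A_j$. Substituting in \eqref{F} gives $F=a_1a_2\log A_3$ as well.

The same argument applies when $a_1=0$ or $a_2=0$. So the quadratic form $\widetilde F-F$ vanishes on the three coordinate planes. It is therefore zero.

\subsection{The constants $K_3$, $K_4$ and $K_6$}

\emph{The constant $K_3$.} Take $p=1$, unit weights and $a_i=1$. Choose a coordinate $t$ on $X\cong\PP^1$ in which $\cZ$ consists of the cube roots of unity. The function $\log|(1+t^{3/2})/(1-t^{3/2})|$ on $|\arg t|<\pi/3$ and its two rotations form an equilibrium triple. At the triple point $0$ we have $z=2^{2/3}t+\dots$, so $\fr=2^{2/3}$. Comparing \eqref{almost} with \eqref{macmahon} gives $K_3=e^{\zR'(-1)}(16/3)^{1/12}$.

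\emph{The constant $K_4$.} When $k=4$, we may choose the modification of $q$ so that
\[
q=e^{-2\re\zeta^2}|v_2|^2+e^{2\re\zeta^2}|v_1+\gamma v_2|^2
\]
in the whole $\zeta$-plane, with $\gamma$ smooth and real. Then $c'_4=\frac1{4\pi}\int_\C e^{4\re\zeta^2}|\nabla\gamma|^2$.

Apply (Q2) to the subbundle $\{v_2=0\}$ of $E_N$, once for $H_q$ and once for $H'$. In the disc this subbundle is spanned by $y_+$. The two metrics induce the same metric on it. On the quotient they agree up to a factor $1+O(R^{-2})$, which differs from $1$ only on $R\le|\zeta|\le2R$. For $H_q$, the disc contributes $c'_4+o(1)$ to $\frac1\pi\int|\beta|^2$. For $H'$ it contributes $o(1)$, since $\beta=0$ on $|\zeta|\le R$ and $\beta=O(R^{-2})$ on the annulus. Hence $c''_4=-c'_4$, and $K_4=1$.

\emph{The constant $K_6$.} View a tiling of the regular hexagon of side $n=2N$ as $n$ non-intersecting paths with $2n$ steps. Give the two kinds of step the weights $(1,\frac13)$ at even times and $(\frac13,1)$ at odd times. This weighting has $p=2$, so $g=0$ and all theta factors equal $1$. By the Lindstr\"om--Gessel--Viennot lemma, $Z_N$ is the $n\times n$ Toeplitz determinant with symbol $(1+z/3)^n(1+1/(3z))^n$. Gessel's identity \cite{Ge} and the RSK correspondence give
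\[
Z_N=(9/8)^{n^2}\,\mathbb P(G_n\le n),
\]
where $G_n$ is the last passage time in an $n\times n$ square with independent geometric weights of parameter $1/9$.

Johansson's theorem \cite{Jo} states that for geometric weights of parameter $t^2$, the variable $n^{-1/3}\big(G_n-\frac{2t}{1-t}n\big)$ converges in law to a positive multiple of the GUE Tracy--Widom variable. For $t=1/3$ the centering is exactly $n$. So $Z_N\sim F_{\mathrm{GUE}}(0)\,(9/8)^{4N^2}$.

Since $0<F_{\mathrm{GUE}}(0)<1$, this is incompatible with the first three entries of \eqref{almost}. The example therefore has a triple point with $k=6$, and $K_6=F_{\mathrm{GUE}}(0)$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
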